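\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
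\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}
\title{The Non-Ergodic Phase of Critical Erd\H os--R\'enyi Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the localization exponent of the eigenvectors outside the bulk of the spectrum of an Erd\H os--R\'enyi graph with $N$ vertices and expected degree $d=b\log N$. If the density of states at the eigenvalue is $N^{\rho+o(1)}$, then the unit eigenvector $w$ satisfies $\|w\|_\infty^2=N^{-\max\{2\rho-1,0\}+o(1)}$. For $\rho>1/2$ it is spread over $N^{2\rho-1+o(1)}$ vertices, so the graph has a delocalized but non-ergodic phase. This proves a prediction of Tarzia. For $\rho<1/2$ every eigenvector is localized around a bounded number of vertices, and for $\rho<1/4$ around a single vertex. Alt, Ducatez, and Knowles proved localization for $\rho<1/24$ and predicted the range $\rho<1/4$.

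The proof uses the exact recursion at a high degree vertex in place of an approximate eigenvector. We show that the recursion smooths the energy of the vertex down to a polynomially small scale.
\end{abstract}

\section{Introduction}

An eigenvector of a graph on $N$ vertices may be spread over the whole graph, or it may be concentrated near a bounded number of vertices. There is a third possibility, called non-ergodic delocalization, in which it occupies $N^\gamma$ vertices for some $0<\gamma<1$. Whether this happens on sparse random graphs has been much discussed in physics, where these graphs serve as models for the state space of an interacting quantum system. See \cite{KKCA15,Tar22} for this background and \cite{Gui21} for a survey of the spectral theory of random graphs.

We study this question for the Erd\H os--R\'enyi graph $\mathcal G(N,\frac dN)$ at the critical scale $d=b\log N$, with $b>0$ fixed. Let $A$ be its adjacency matrix and $H=A/\sqrt d$. We always disregard the Perron eigenvalue, which is close to $\sqrt d$. The bulk of the spectrum is $[-2,2]$, and away from $0$ and $\pm2$ its unit eigenvectors satisfy $\|w\|_\infty^2=N^{-1+o(1)}$ \cite{ADK21a}. When
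\[
b<b_*:=\frac1{2\log2-1},
\]
there are also eigenvalues outside the bulk. A vertex of degree $ad$ with $a>2$ produces two of them, near $\pm\Lambda(a)$, where $\Lambda(a)=a/\sqrt{a-1}$ \cite{ADK21b,TY21}. Counting such vertices shows that the density of states at $|\lambda|>2$ is $N^{\rho(\lambda)+o(1)}$, where
\begin{equation}\label{eq:rho}
\rho(\lambda):=1-b\big(a(\lambda)\log a(\lambda)-a(\lambda)+1\big),\qquad a(\lambda):=\Lambda^{-1}(|\lambda|)\in[2,\infty).
\end{equation}
The exponent $\rho$ decreases from $1-b/b_*$ at $|\lambda|=2$ to $0$ at the edge of the spectrum. Alt, Ducatez, and Knowles call this region the semilocalized phase, and they proved the following about it.

\begin{thm}[\cite{ADK21a,ADK24}]\label{thm:old}
Fix $b\in(0,b_*)$ and $\kappa>0$. With high probability, every unit eigenvector $w$ of $H$ with eigenvalue $|\lambda|\geq2+\kappa$ satisfies $\|w\|_\infty^2\geq N^{-\rho(\lambda)-o(1)}$. If $\rho(\lambda)\leq\frac1{24}-\kappa$, then $w$ is exponentially localized around a single vertex.
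\end{thm}

For $\rho>1/24$, this allows an eigenvector to occupy anything from one to $N^{\rho}$ high degree vertices. On the basis of heuristics and numerics, Tarzia \cite[Equation (8)]{Tar22} predicted that the correct number is $N^{\gamma(\lambda)}$, where
\[
\gamma(\lambda):=\max\{2\rho(\lambda)-1,\,0\}.
\]
The existence of eigenvectors with an exponent strictly between $0$ and $1$ is left open in \cite[Section 1.1]{ADK24}. It is also predicted there that $\frac1{24}$ can be replaced by $\frac14$.

\subsection{Main results}

Throughout we fix $b\in(0,b_*)$ and a small $\kappa>0$, and we set
\[
\cI:=\{\lambda\in\R:2+\kappa\leq|\lambda|\leq1/\kappa\}.
\]
For small $\kappa$, the upper limit only removes the Perron eigenvalue. We write $B_r(\cX)$ for the set of vertices within distance $r$ of a set $\cX$. Our first theorem confirms Tarzia's exponent for all eigenvectors simultaneously.

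\begin{thm}\label{thm:main}
Fix $\epsilon>0$. With high probability, every unit eigenvector $w$ of $H$ with eigenvalue $\lambda\in\cI$ satisfies
\begin{equation}\label{eq:sup}
N^{-\gamma(\lambda)-\epsilon}\leq\|w\|_\infty^2\leq N^{-\gamma(\lambda)+\epsilon}.
\end{equation}
Moreover, there is a set $\cX$ of vertices of degree at least $2d$, with $N^{\gamma(\lambda)-\epsilon}\leq|\cX|\leq N^{\gamma(\lambda)+\epsilon}$, such that
\begin{equation}\label{eq:decay}
\|w|_{\cX}\|\geq c\qquad\text{and}\qquad\|w|_{[N]\setminus B_r(\cX)}\|\leq Ce^{-cr}+o(1)\quad\text{for all }r\geq0.
\end{equation}
Here $c,C>0$ depend only on $\kappa$.
\end{thm}

By H\"older's inequality, it follows that $\sum_x|w_x|^{2q}=N^{-(q-1)\gamma(\lambda)+o(1)}$ for every fixed $q>1$. The range $\rho>1/2$ is nonempty exactly when $b<b_*/2\approx1.29$. In particular, the non-ergodic phase is present for some $b>1$, where the graph is connected.

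On the other side of the transition we can count the centers.

\begin{thm}\label{thm:loc}
Fix $\rho_0\in[0,\frac12)$ and $\epsilon>0$. With high probability, every unit eigenvector of $H$ with eigenvalue $\lambda\in\cI$ and $\rho(\lambda)\leq\rho_0$ satisfies \eqref{eq:decay} for a set $\cX$ with
\[
|\cX|\leq\frac1{1-2\rho_0}.
\]
In particular $\|w\|_\infty\asymp1$, and $\cX$ is a single vertex if $\rho_0<\frac14$. For any $\rho_0<\frac12$, in any orthonormal family of these eigenvectors, all but at most $N^{2\rho_0-1/2+\epsilon}$ have $|\cX|=1$.
\end{thm}

Since $2\rho_0-\frac12<\rho_0$, a single center is typical all the way up to the transition. Both theorems rest on the following local law.

\begin{thm}\label{thm:law}
Fix $\epsilon,\nu>0$. Let $E\in\cI$ and $0<\eta\leq N^{-\epsilon}$, set $\theta=\eta+N^{\rho(E)-1}$, and assume $N\eta\theta\geq N^\epsilon$. For $N$ large, uniformly in $E$ and $\eta$, with probability at least $1-N^{-\nu}$,
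\[
N^{-\epsilon}\theta\leq\frac1N\im\Tr(H-E-i\eta)^{-1}\leq N^\epsilon\theta.
\]
\end{thm}

When $\rho(E)>1/2$, this holds down to $\eta=N^{-\rho(E)+\epsilon}$, which is within a factor $N^\epsilon$ of the mean eigenvalue spacing.

\subsection{Idea of Proof}

Heuristically, each high degree vertex has an energy, these energies are spaced by $N^{-\rho}$, and two such vertices typically interact with strength $N^{-1/2}$. The interaction should therefore broaden each energy by $N^{\rho}\cdot N^{-1}$, and an interval of this width contains $N^{2\rho-1}$ energies. The difficulty is that all of these scales are polynomial in $N$. An eigenvector guessed from the first few spheres around a vertex is only accurate up to a power of $\log N$.

Our approach resembles the way Hiesmayr and McKenzie \cite{HM23} overcame a lack of accuracy at the spectral edge of constant degree graphs. They work with the true eigenvector of a neighborhood, whose eigenvalue solves an exact continued fraction. Each sphere enters the fraction at a finer scale than the one before, so the randomness of a further sphere separates eigenvalues that the nearer spheres leave tied. They need the randomness of two spheres, and we need about $\log N/\log d$ of them. We therefore never expand the fraction. We show that one step of it holds in distribution for the resolvent of the whole graph, cycles included. In Fourier space, this step turns decay of a characteristic function at frequency $\xi/d$ into decay at frequency $\xi$. Iterating gives matching upper and lower bounds on the probability that a vertex is resonant.

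To obtain delocalization, we must show that resonant vertices influence almost all other vertices. Small sets of vertices span few edges, and this forces a solution of the eigenvalue equation to lose only a factor $d^{o(1)}$ of its mass each time we enlarge the set on which it is largest by a factor $\sqrt d$. The total loss is $N^{o(1)}$. Hence the typical imaginary part of a diagonal resolvent entry is within $N^{o(1)}$ of the average. Theorem \ref{thm:law} and the upper bound in \eqref{eq:sup} follow by induction on the scale $\eta$.

For the opposite bound, we again use exact solutions. Given a bounded set $T$ of high degree vertices, we attach to each of them the vector that solves the eigenvalue equation off $T$. Testing an eigenvector against these vectors shows that it can be large on all of $T$ only if each vertex of $T$ takes part in a resonance. This bounds the level sets of every eigenvector.

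\subsection{Related Work}

The closest work is \cite{ADK24}, which followed the analysis of the spectral edge in \cite{ADK23}. It also uses exact eigenvectors, of the graph with all but one high degree vertex removed, and it obtains anticoncentration by applying Kesten's inequality sphere by sphere. Recent work treats semilocalization in inhomogeneous graphs \cite{BK26}, delocalization in directed and bipartite graphs \cite{AT26,AWa26}, and the mobility edge of the Anderson model on random regular graphs \cite{LL26}. The preprint \cite{ADK26} concerns quantum dynamics on the present graph; we have not been able to compare our results with it.

Non-ergodic delocalization was predicted for the Rosenzweig--Porter model in \cite{KKCA15} and proved in \cite{SW19,Ben20}. That model is a diagonal matrix plus an independent Wigner matrix. Here the energies and the interactions are both functions of one discrete graph. Delocalization through rare resonances was established for the Anderson model on an infinite tree by Aizenman and Warzel \cite{AW13}.

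Several of our tools are borrowed. The distributional recursion goes back to \cite{AAT73}. The moment argument in Proposition \ref{prop:fixed} follows the method of \cite{Cha07}, and the tail recursion in Proposition \ref{prop:improve} is the one used for bounded size bias couplings \cite{GG11,AB15}. Lemma \ref{lem:spread} is in the spirit of the non-localization theorem of Brooks and Lindenstrauss \cite{BL13}.

\subsection{Extension of results}

The additive $o(1)$ in \eqref{eq:decay} comes from the profiles of \cite{ADK21a}. In the range $\rho<1/24$, the decay estimate of \cite{ADK24} has no such term, and we do not remove it here. We also do not prove that eigenvectors with two centers appear once $\rho>1/4$. Tarzia further predicts Poisson eigenvalue statistics for $\rho<1/2$ and Wigner--Dyson statistics for $\rho>1/2$. This would require finer estimates than ours, which allow factors of $N^{o(1)}$.

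\subsection{Overview of the paper}

Section \ref{sec:prelim} collects notation and the results we quote. Section \ref{sec:rec} derives the recursion. Sections \ref{sec:anti} and \ref{sec:spread} apply it to the real and imaginary parts of the resolvent. We prove Theorem \ref{thm:law} in Section \ref{sec:density}, and Theorems \ref{thm:main} and \ref{thm:loc} in Section \ref{sec:vec}. Routine graph estimates are in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\Gamma_x$ for the set of neighbors of $x$, $\alpha_x=|\Gamma_x|$ for its degree, and $\one_x$ for the corresponding basis vector. Eigenvectors are real. Constants may depend on all fixed parameters, and $N$ is always large.

We write $N^{-\infty}$ for a quantity that is $O(N^{-\nu})$ for every fixed $\nu$. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $N^{-\infty}$, uniformly in the deterministic parameters involved. We take unions of polynomially many such failures without comment. Each $o(1)$ is bounded by a deterministic sequence tending to zero.

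Let $m=m(E)$ be the Stieltjes transform of the semicircle law. For $E\in\cI$ it is real, and
\[
m=-\frac1{E+m},\qquad c\leq|m|\leq1-c,\qquad a(E)=-\frac Em.
\]

\begin{dfn}[Choice of parameters]
Fix $\ell>0$ with $500\ell\leq b/b_*$; it will be taken small at the end. Set $L:=N^\ell$ and $K:=\log d$. For $z=E+i\eta$, set
\[
t:=N^{\rho(E)-1},\qquad\theta:=\eta+t,\qquad\Xi:=L^{10}/\theta.
\]
We work in the domain $\cD:=\{z:E\in\cI,\ 0<\eta\leq L^{-100},\ N\eta\theta\geq L^{100}\}$.
\end{dfn}

We have $t\leq L^{-500}$ and $L^{500}\leq N$. Thus on $\cD$,
\begin{equation}\label{eq:scales}
L^{50}N^{-1/2}\leq\theta\leq2L^{-100},\qquad\frac1{N\eta}\leq L^{-100}\theta,\qquad\eta\geq\frac1N,\qquad\Xi\leq N.
\end{equation}

\subsection{Resolvents}

For $T\subset[N]$, let $G^{(T)}$ be the resolvent at $z$ of the restriction of $H$ to $[N]\setminus T$, padded with zeros to an $N\times N$ matrix. It is symmetric. Let $\mu^{(T)}$ be the empirical distribution of its $N$ diagonal entries, and let $\tau^{(T)}:=\frac1N\im\Tr G^{(T)}$. We omit $T$ when it is empty, and we write $u_x:=\im G_{xx}$. For $x\in T$, set
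\[
h_x:=d^{-1/2}\sum_{y\in\Gamma_x\setminus T}\one_y,\qquad\Sigma_x:=\langle h_x,G^{(T)}h_x\rangle.
\]
The vectors $h_x$ are independent of each other, of $G^{(T)}$, and of the edges inside $T$. When no $T$ is specified, $\Sigma_x$ refers to $T=\{x\}$. We write $\E_x$ for the expectation given the graph on $[N]\setminus\{x\}$.

The Schur complement formula and the Ward identity read
\begin{equation}\label{eq:schur}
G_{xx}=-\frac1{z+\Sigma_x},\qquad\eta\|G^{(T)}f\|^2=\im\langle f,G^{(T)}f\rangle.
\end{equation}
On a tree, iterating the first formula gives the continued fraction of \cite{HM23}. The second gives
\begin{equation}\label{eq:ward}
\frac1{N^2}\sum_{y,y'}|G^{(T)}_{yy'}|^2=\frac{\tau^{(T)}}{N\eta}.
\end{equation}
We also have $G_{yy}-G^{(x)}_{yy}=G_{xy}^2/G_{xx}$ for all $y$, and $\sum_y|G_{xy}|^2=u_x/\eta$. Removing vertices one at a time,
\begin{equation}\label{eq:remove}
\frac1N\sum_y|G_{yy}-G^{(T)}_{yy}|\leq\frac{|T|}{N\eta}.
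\end{equation}

\subsection{Structure of the graph}

Let $\cL:=\{x:\alpha_x<d/2\}$ be the set of low degree vertices.

\begin{dfn}\label{dfn:omega}
Let $\Omega$ be the event that the following hold.
\begin{enumerate}
\item All degrees are at most $Kd$, at most $NL^{-400}$ vertices have degree at least $2d$, and $|\cL|\leq N/4$.
\item Every set $S$ with $|S|\leq N/d^4$ spans at most $\frac32|S|+K$ edges.
\item Every vertex $x$ has at most $K$ neighbors that lie in $\cL$ or are adjacent to $\cL\setminus\{x\}$.
\end{enumerate}
\end{dfn}

\begin{lemma}\label{lem:omega}
The event $\Omega$ holds w.v.h.p.
\end{lemma}

The proof is in Appendix \ref{sec:app}. Given $E\in\cI$ and a small fixed $\delta>0$, we define the set of high degree vertices
\[
\cV:=\{x:a(|E|-2\delta)\,d\leq\alpha_x\leq Kd\}.
\]
Let $n=N-O(1)$ and $k=(a+o(1))d$ with $a\geq2$ bounded. By Stirling's formula, a $\Bin(n,d/N)$ variable equals $k$ with probability $N^{-b(a\log a-a+1)+o(1)}$, and the same estimate holds for its upper tail at $k$. Hence, for fixed $\epsilon>0$, we can choose $\delta$ so that for every fixed $p$,
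\begin{equation}\label{eq:bin}
\P\big(\Bin(n,\tfrac dN)\geq a(|E|-2\delta)d-p\big)\leq N^\epsilon t,\qquad
\P\big(\Bin(n,\tfrac dN)=k\big)\geq N^{-\epsilon}t\ \text{ if }k=(a(E)+o(1))d.
\end{equation}

\subsection{Spectral properties of the graph}

We quote two spectral results. The first is the semicircle law for $d\to\infty$; see \cite[Section 2]{Gui21}. Changing the edges at one vertex changes each eigenvalue count by at most a constant. So by the bounded differences inequality, w.v.h.p.\ the eigenvalue distribution of $H$ is within Kolmogorov distance $o(1)$ of the semicircle law. The second is semilocalization.

\begin{lemma}[{\cite[Theorem 1.2, Remark 1.3, Corollary 1.6]{ADK21a}}]\label{lem:adk}
There are $c_0,c,C>0$ depending only on $\kappa$ such that, for each small enough fixed $\delta>0$, the following holds w.v.h.p. Let $w$ be a unit eigenvector with eigenvalue $2+\kappa/2\leq|\lambda|\leq2/\kappa$, and let
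\[
\cW:=\{x:\alpha_x\geq2d,\ |\Lambda(\alpha_x/d)-|\lambda||\leq\delta\}.
\]
Then $\|w|_\cW\|^2\geq c_0$. Moreover, $w$ is within distance $o(1)$ of the span of unit vectors $v(x)$, $x\in\cW$, which have disjoint supports and satisfy $|v(x)_x|\geq c$ and $\|v(x)|_{[N]\setminus B_r(x)}\|\leq Ce^{-cr}$ for all $r\geq0$.
\end{lemma}

On $\Omega$, we have $\cW\subset\cV$ whenever $|\lambda-E|\leq\delta$.

\begin{lemma}\label{lem:basic}
For $z\in\cD$, w.v.h.p.\ there are $O(NL^{-400})$ eigenvalues within $\delta$ of $E$, and
\begin{equation}\label{eq:basic}
\min_yu_y\geq\frac\eta{2K},\qquad N\tau\leq C\Big(\sum_{x\in\cV}u_x+N\eta\Big).
\end{equation}
\end{lemma}

\begin{proof}
Each unit eigenvector with eigenvalue within $\delta$ of $E$ has mass at least $c_0$ on $\cV$, so there are at most $|\cV|/c_0$ such eigenvalues. For the same reason, they contribute at most $c_0^{-1}\sum_{\cV}u_x$ to $N\tau=\sum_j\eta/|\lambda_j-z|^2$. The others contribute at most $N\eta/\delta^2$. Finally, $1\leq\|(H-z)\one_y\|^2\|G\one_y\|^2\leq2Ku_y/\eta$.
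\end{proof}

\section{The Recursion}\label{sec:rec}

We will prove Theorem \ref{thm:law} by showing that a weak version of it improves itself. In this section, we use the weak version to show that $\mu$ is almost invariant under one step of the continued fraction.

\begin{dfn}
A deterministic subset of $\cD$ is \emph{controlled} if, uniformly for $z=E+i\eta$ in it, w.v.h.p.
\[
L^{-1}\theta(E+i\eta')\leq\tau(E+i\eta')\leq L\,\theta(E+i\eta')\qquad\text{for all }\eta'\in[\eta,L^{-100}].
\]
\end{dfn}

\begin{assumption}\label{ass}
From here through Proposition \ref{prop:improve}, $z$ lies in a controlled set.
\end{assumption}

By \eqref{eq:scales} and \eqref{eq:remove}, we then have $\tau^{(T)}=(1+o(1))\tau$ w.v.h.p.\ for bounded $|T|$. Fix a value $\delta_0\leq1$ of $\delta$ allowed in Lemma \ref{lem:adk}, and set $C_0:=1+1/\delta_0$.

\begin{lemma}\label{lem:outliers}
W.v.h.p., $\mu(|g|>C_0)\leq L^{-98}$, and $\bar g:=\int_{|g|\leq C_0}\re g\,d\mu(g)=m+o(1)$.
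\end{lemma}

\begin{proof}
Write $G=G^{\rm near}+G^{\rm far}$, where $G^{\rm near}$ comes from the eigenvalues within $\delta_0$ of $E$. Then $|G^{\rm far}_{yy}|\leq C_0-1$, and $\frac1N\Tr G^{\rm far}=m+o(1)$ by the semicircle law. For $\eta'\in[\eta,L^{-100}]$, at most $2N\eta'\tau(E+i\eta')\leq4N\eta'L^{-99}$ eigenvalues lie within $\eta'$ of $E$. Summing over dyadic $\eta'$, and using Lemma \ref{lem:basic} for the remaining eigenvalues,
\[
\frac1N\sum_y|G^{\rm near}_{yy}|\leq\frac1N\sum_{|\lambda_j-E|\leq\delta_0}\frac1{|\lambda_j-z|}=O(L^{-99}\log N+L^{-300})\leq L^{-98}.
\]
Both claims follow, since $|G_{yy}|>C_0$ forces $|G^{\rm near}_{yy}|>1$.
\end{proof}

Define $\psi(\zeta):=-\bar\zeta/\max\{|\zeta|,1/C_0\}^2$. This function is $C_0^2$-Lipschitz and equals $-1/\zeta$ for $|\zeta|\geq1/C_0$. Let $D\sim\Bin(N-1,d/N)$, and let $g_1,g_2,\dots$ be independent samples from $\mu$. We set
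\[
X:=\frac1d\sum_{i=1}^Dg_i,\qquad\Phi\mu:=\text{the law of }\psi(z+X).
\]
We write $\bP$ and $\bE$ for probability and expectation over such auxiliary variables, with the graph held fixed.

\begin{prop}\label{prop:fixed}
Let $f:\C\to[-1,1]$ be deterministic and $\Xi$-Lipschitz. Then w.v.h.p.\ $|\mu(f)-\Phi\mu(f)|\leq L^{-30}$.
\end{prop}

\begin{proof}
Set $F:=\mu(f)-\Phi\mu(f)$, and define $F^{(x)}$ in the same way from $\mu^{(x)}$. By \eqref{eq:remove}, replacing $\mu$ by $\mu^{(x)}$ changes each of the two terms by $O(\Xi/(N\eta))=O(L^{-90})$, for every graph.

By \eqref{eq:ward} and Cauchy--Schwarz, w.v.h.p.
\[
\E_x\Big|\Sigma_x-\frac1d\sum_{y\in\Gamma_x}G^{(x)}_{yy}\Big|\leq\frac d{N^2}\sum_{y,y'}|G^{(x)}_{yy'}|\leq d\sqrt{\frac{\tau^{(x)}}{N\eta}}\leq L^{-49}\theta.
\]
The set $\Gamma_x$ can be coupled to agree with $D$ independent uniform samples from $[N]$ except with probability $O(d^2/N)$. Therefore $f_x:=f(\psi(z+\Sigma_x))$ satisfies $\E_xf_x=\Phi\mu(f)+O(L^{-38})$ w.v.h.p. Also $f_x=f(G_{xx})$ whenever $|G_{xx}|\leq C_0$. By Lemma \ref{lem:outliers}, w.v.h.p.
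\[
F=\frac1N\sum_x(f_x-\E_xf_x)+O(L^{-38}).
\]
Fix an integer $p$, multiply by $F^{2p-1}$, and take expectations. As $f_x-\E_xf_x$ is orthogonal to $(F^{(x)})^{2p-1}$, we obtain
\[
\E F^{2p}\leq CL^{-90}\,\E(|F|+L^{-90})^{2p-2}+CL^{-38}\,\E|F|^{2p-1}+N^{-\infty}.
\]
H\"older's inequality gives $(\E F^{2p})^{1/2p}=O(L^{-38})$, and Markov's inequality finishes the proof.
\end{proof}

We will use three families of test functions:
\begin{equation}\label{eq:tests}
\min\{1,|g-s|\}^4\ \ (s\in[-2,2]),\qquad e^{i\xi\re g}\ \ (|\xi|\leq\Xi),\qquad\min\{1,(\tfrac2s\im g-1)_+\}\ \ (\tfrac2\Xi\leq s\leq1).
\end{equation}
On $|g|\leq N$, each is $N^{O(1)}$-Lipschitz in its parameter. A union bound over a net shows that, w.v.h.p., $\mu(f)=\Phi\mu(f)+O(L^{-30})$ for all of them simultaneously.

\section{Anticoncentration}\label{sec:anti}

We now iterate the recursion in Fourier space. Let $\varphi(\xi):=\int e^{i\xi\re g}\,d\mu(g)$.

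\begin{prop}\label{prop:fourier}
W.v.h.p., the following hold.
\begin{enumerate}
\item For $|\xi|\leq d^{1.1}$, we have $|\varphi(\xi)|\leq\exp(-c\min\{\xi^2/d,\,d^{-1/2}\})$.
\item Uniformly for $d^{1.1}\leq|\xi|\leq\Xi$, we have $\varphi(\xi)=o(1)$.
\item There is $\varsigma\asymp1$ such that $\varphi(\xi)=\exp\big(i\xi\bar g-\frac{\varsigma\xi^2}{2d}+o(\frac1d)\big)$, uniformly for bounded $\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
We fix a graph for which the conclusions of Section \ref{sec:rec} hold, and take $\xi>0$.

\emph{Step 1: Concentration.} Let $\tilde g_i:=\re g_i\cdot\one_{|g_i|\leq C_0}$, which has mean $\bar g$. Except with probability $dL^{-98}$, we have $\re X=\frac1d\sum_{i\leq D}\tilde g_i$. This compound binomial sum of bounded variables has fourth central moment $O(d^{-2})$. Moreover, $\bE\im X\leq\tau\leq L\theta$. Hence
\begin{equation}\label{eq:conc}
\bE\min\{1,|X-\bar g|\}^4=O(d^{-2}).
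\end{equation}
Apply the first test function in \eqref{eq:tests} with $s=-1/(E+\bar g)$. As $\psi$ is Lipschitz, we get $\bE|\tilde g_1-s|^4=O(d^{-2})$, and so
\begin{equation}\label{eq:fourth}
\bE|\tilde g_1-\bar g|^4=O(d^{-2}).
\end{equation}
A Taylor expansion now gives statement 3 with $\varsigma=d\operatorname{Var}(\tilde g_1)=O(1)$. The lower bound on $\varsigma$ will follow from statement 1 at $\xi=1$.

\emph{Step 2: A recursion between frequencies.} Let $\chi$ be a smooth cutoff that equals $1$ on $[m-\frac14,m+\frac14]$ and is supported in $[m-\frac12,m+\frac12]$. On its support, $\frac12\leq|E+x|\leq C$. Set $F_\xi(x):=\chi(x)e^{-i\xi/(E+x)}$.

With probability $1-o(1)$, we have $D\geq d/2$, $\chi(\re X)=1$, and $\eta+\im X\leq L^2\theta$. Here we used \eqref{eq:conc} and Markov's inequality. On this event,
\[
\re\psi(z+X)=-\frac1{E+\re X}+O(L^4\theta^2),
\]
and $L^4\theta^2=o(1/\Xi)$. The second test function therefore gives, uniformly for $\xi\leq\Xi$,
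\begin{equation}\label{eq:phi}
\varphi(\xi)=\bE\big[F_\xi(\re X)\one_{D\geq d/2}\big]+o(1).
\end{equation}
Write $F_\xi(x)=\int\hat F_\xi(s)e^{isx}\,ds$. Given $D$, the expectation of $e^{is\re X}$ is $\varphi(s/d)^D$. The phase in the integral defining $\hat F_\xi(s)$ has derivative $\xi/(E+x)^2-s$. So for a large constant $C_1$, two integrations by parts give $\hat F_\xi(s)=O((\xi+|s|)^{-2})$ when $s\notin[\xi/C_1,C_1\xi]$. For all $s$ we have $|\hat F_\xi(s)|\leq1$. Thus
\begin{equation}\label{eq:freq}
|\varphi(\xi)|\leq C_1\xi\sup_{\frac\xi{C_1d}\leq s\leq\frac{C_1\xi}d}|\varphi(s)|^{d/2}+\frac C\xi+o(1).
\end{equation}

\emph{Step 3: The first frequencies.} Call $U$ \emph{good} if $|\varphi|\leq\frac12$ on $[U,2U]$. By \eqref{eq:fourth}, $\re X-\bar gD/d$ is of order $1/d$ in probability. Up to an error of the same order, $-1/(E+\re X)$ is therefore a constant plus $\beta D/d$, where $\beta=\bar g/(E+\bar g)^2=m^3+o(1)$. For $\xi\leq2d^{0.9}$, \eqref{eq:phi} gives
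\[
|\varphi(\xi)|=|\bE e^{i\xi\beta D/d}|+o(1)\leq e^{-c\xi^2/d}+o(1).
\]
So for some constant $C_2$, every $U\in[C_2\sqrt d,d^{0.9}]$ is good.

Suppose $U$ is good and $0<s\leq2U$. There is an integer $n\leq2U/s$ with $ns\in[U,2U]$. The inequality $1-\cos nx\leq n^2(1-\cos x)$ gives $\frac34\leq1-|\varphi(ns)|^2\leq n^2(1-|\varphi(s)|^2)$. Hence
\begin{equation}\label{eq:down}
|\varphi(s)|\leq\exp\Big(-\frac{s^2}{11U^2}\Big)\qquad\text{for }0<s\leq2U.
\end{equation}
If $U\leq d^2$ is good and $\xi\in[Ud^{0.55},2Ud^{0.95}]$, then \eqref{eq:down} bounds the supremum in \eqref{eq:freq} by $\exp(-cd^{0.1})$, so $\varphi(\xi)=o(1)$. One application covers $[C_2d^{1.05},2d^{1.85}]$, and a second covers $[C_2d^{1.6},2d^{2.8}]$. Thus $\varphi=o(1)$ on $[d^{1.1},d^{2.8}]$. Statement 1 follows: use \eqref{eq:down} with $U=C_2\sqrt d$ for $\xi\leq C_2\sqrt d$, and with $U=d^{1.1}$ for $\xi\in[d^{0.9},d^{1.1}]$.

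\emph{Step 4: Induction.} Choose $\varpi=o(1)$ with $\varpi\geq1/d$ that bounds $|\varphi|$ on $[d^{1.1},d^{2.8}]$, and also bounds the sum of the last two terms of \eqref{eq:freq} for $\xi\geq d^{2.8}$. We claim that $|\varphi|\leq2\varpi$ on $[d^{1.1},\Xi]$. For $\xi\geq d^{2.8}$, the supremum in \eqref{eq:freq} is over a subset of $[d^{1.1},\xi/2]$. If the claim holds there, then $|\varphi(\xi)|\leq C_1N(2\varpi)^{d/2}+\varpi\leq2\varpi$, because $d\asymp\log N$. Induction over dyadic intervals proves statement 2.
\end{proof}

\section{Spreading}\label{sec:spread}

The average $\tau$ of the $u_y$ can be dominated by a few resonant vertices. We show that a typical $u_y$ is nevertheless almost as large as $\tau$. The first step is deterministic, given $\Omega$ and \eqref{eq:basic}.

\begin{lemma}\label{lem:spread}
W.v.h.p., at least $n_0:=\lfloor N/d^7\rfloor$ vertices satisfy $u_y\geq N^{-o(1)}\tau$.
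\end{lemma}

\begin{proof}
Order $[N]\setminus\cL$ by decreasing $u_y$, and let $\cT(n)$ be the sum of $u_y$ over all but the first $n$ of these vertices. By \eqref{eq:basic}, $\cT(n)\geq N\eta/(4K)$ for $n\leq n_0$, and $N\tau\leq CK\,\cT(0)$. We claim that
\begin{equation}\label{eq:tail}
\cT(\lfloor n/\sqrt d\rfloor)\leq CK^2\,\cT(n)\qquad\text{for }1\leq n\leq n_0.
\end{equation}
Iterating this $O(\log N/\log d)$ times gives $\cT(0)\leq N^{o(1)}\cT(n_0)$, since $K=d^{o(1)}$. The lemma follows, as each of the first $n_0$ vertices has $u_y\geq\cT(n_0)/N$.

To prove \eqref{eq:tail}, let $U$ consist of the first $n$ vertices. Call $y\notin U\cup\cL$ a \emph{private neighbor} of $x\in U$ if $x$ is its only neighbor in $U\cup\cL$. Let $W$ be the set of vertices outside $U$ with at least two neighbors in $U$. The set $U\cup W$ spans at least $2|W|$ edges and, by $\Omega$, at most $\frac32(n+|W|)+K$. So $|W|\leq3n+2K$, and $U\cup W$ spans at most $5Kn$ edges. It follows that all but at most $80Kn/d\leq n/\sqrt d$ vertices of $U$ have at most $d/8$ neighbors in $U\cup W$. Let $U'$ be the set of these vertices. By property 3 of $\Omega$, each has at least $d/2-d/8-K\geq d/4$ private neighbors.

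Let $S:=B_2(U)\setminus(U\cup\cL)$, so that $|S|\leq N/d^4$, and let $H_S$ be the restriction of $H$ to $S$. Every subset of $S$ has average degree at most $3K$. Hence the edges in $S$ can be oriented with all out-degrees at most $3K$. The in-degrees are at most $Kd$, so the Schur test gives $\|H_S\|\leq2\sqrt3K$ and $\|H_S-z\|\leq5K$.

The vectors $v_y:=\sqrt\eta\,G\one_y$ satisfy $\|v_y\|^2=u_y$. If $y$ is a private neighbor of $x$, then $y$ and all of its other neighbors lie in $S$. The identity $G(H-z)\one_y=\one_y$ becomes
\[
d^{-1/2}v_x=\sqrt\eta\,\one_y-\sum_{y'\in S}(H_S-z)_{yy'}v_{y'}.
\]
Take squared norms and sum over all private neighbors of vertices in $U'$. This gives
\[
\frac14\sum_{x\in U'}u_x\leq2N\eta+50K^2\sum_{y\in S}u_y\leq CK^2\,\cT(n).
\]
Since $\cT(\lfloor n/\sqrt d\rfloor)\leq\cT(n)+\sum_{x\in U'}u_x$, we obtain \eqref{eq:tail}.
\end{proof}

A bounded number of steps of the recursion now reaches almost every vertex.

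\begin{prop}\label{prop:typical}
W.v.h.p., all but $o(N)$ vertices satisfy $u_y\geq N^{-o(1)}\tau$.
\end{prop}

\begin{proof}
Let $Q(s):=\mu(\im g\geq s)$, for $d^2/\Xi\leq s\leq1$. Suppose that $D\leq Kd$, that $|g_i|\leq C_0$ for all $i\leq D$, and that $\im g_i\geq s$ for some $i\leq D$. Then $\im\psi(z+X)\geq s/(CK^2d)\geq2s/d^2$. The last of the three conditions fails with probability $(1-dQ(s)/N)^{N-1}$. The third test function in \eqref{eq:tests}, with parameter $2s/d^2$, gives
\[
Q(s/d^2)\geq1-e^{-dQ(s)/2}-O(L^{-30}).
\]
By Lemma \ref{lem:spread}, $Q(s_0)\geq d^{-7}/2$ for some $s_0=N^{-o(1)}\tau$, and $s_0/d^{16}\geq1/\Xi$ because $\tau\geq\theta/L$. Seven iterations give $Q(s_0/d^{14})\geq c$, and one more gives $Q(s_0/d^{16})=1-o(1)$.
\end{proof}

\section{Eigenvalue Density}\label{sec:density}

We now estimate the effect of attaching one vertex to the rest of the graph, and deduce Theorem \ref{thm:law}. Fix $\epsilon\in(0,\ell]$, set $M:=N^\epsilon\leq L$, and choose $\delta$ so that \eqref{eq:bin} holds.

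\subsection{Adding a vertex}

\begin{lemma}\label{lem:regular}
Let $T$ be a deterministic set of bounded size. Let $S_k$ be the sum of the real parts of $k$ independent samples from $\mu^{(T)}$. W.v.h.p.:
\begin{enumerate}
\item[\rm(R1)] $\theta/(2L)\leq\tau^{(T)}\leq2L\theta$.
\item[\rm(R2)] $\bP(|S_k-s|\leq r)\leq Cr$ for all $k\geq d/4$, $s\in\R$, and $r\geq1/\Xi$.
\item[\rm(R3)] For some integer $k_*=(a(E)+o(1))d$, we have $\bP(|S_{k_*}+dE|\leq r)\geq cr$ for all $r\in[4/\Xi,1/L]$.
\item[\rm(R4)] $\mu^{(T)}(\im g<\tau^{(T)}/M)=o(1)$.
\end{enumerate}
\end{lemma}

We call $G^{(T)}$ \emph{regular} if these four properties hold. This event depends only on the graph on $[N]\setminus T$. So does $k_*$, if we take the smallest admissible value.

\begin{proof}
We noted (R1) after Assumption \ref{ass}. By \eqref{eq:remove}, the fraction of $y$ with $|G_{yy}-G^{(T)}_{yy}|\geq\tau/M$ is $O(L^{-98})$. So (R4) follows from Proposition \ref{prop:typical}.

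By \eqref{eq:remove} again, the characteristic function $\varphi_T$ of $S_1$ equals $\varphi+O(L^{-90})$ on $[-\Xi,\Xi]$. Proposition \ref{prop:fourier} then gives, for $k\geq d/4$,
\begin{equation}\label{eq:power}
|\varphi_T(\xi)|^k\leq2e^{-c\min\{\xi^2,\sqrt d\}}\ \text{ for }|\xi|\leq d^{1.1},\qquad|\varphi_T(\xi)|^k=N^{-\infty}\ \text{ for }d^{1.1}\leq|\xi|\leq\Xi.
\end{equation}
Esseen's inequality \cite{Ess66} states that $\bP(|S_k-s|\leq r)\leq Cr\int_{-1/r}^{1/r}|\varphi_T|^k$. This proves (R2).

For (R3), let $k$ be the integer nearest to $-dE/\bar g$. Then $k=(a(E)+o(1))d$ and $|k\bar g+dE|\leq1$. The function $q(x):=(1-x^2)(\sin x/x)^4$ lies below the indicator of $[-1,1]$. Its Fourier transform $\hat q(s)=\int q(x)e^{-isx}dx$ is continuous, is supported in $[-4,4]$, and has $\hat q(0)=\pi/6$. Therefore
\[
\frac1r\bP(|S_k+dE|\leq r)\geq\frac1{2\pi}\int_{-\Xi}^{\Xi}\hat q(r\xi)\,\varphi_T(\xi)^ke^{i\xi dE}\,d\xi.
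\]
Use statement 3 of Proposition \ref{prop:fourier} for bounded $\xi$, and \eqref{eq:power} for the tails. Up to $o(1)$, the right side is $\pi/6$ times the density at $k\bar g+dE$ of a centered Gaussian of variance $k\varsigma/d\asymp1$. This is bounded below.
\end{proof}

\begin{prop}\label{prop:vertex}
Let $x\in T$, where $|T|$ is bounded. Condition on a regular $G^{(T)}$ and on $k=|\Gamma_x\setminus T|\in[d/2,Kd]$. List $\Gamma_x\setminus T$ in uniformly random order as $y_1,\dots,y_k$. Then for every value of $y_1$:
\begin{enumerate}
\item $\P\big(\im\Sigma_x<\tau^{(T)}/(2dM)\mid y_1\big)=N^{-\infty}$.
\item $\E\big[\im\frac{-1}{\zeta+\Sigma_x}\mid y_1\big]\leq M^3$ for all $\zeta$ with $\im\zeta\geq\eta$. Consequently,
\begin{equation}\label{eq:small}
\P(|z+\Sigma_x|\leq r\mid y_1)\leq4M^3r\qquad\text{for all }r\geq0.
\end{equation}
\end{enumerate}
Moreover, if $k=k_*$, then $\E\im\frac{-1}{z+\Sigma_x}\geq M^{-3}$.
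\end{prop}

\begin{proof}
Write $R:=G^{(T)}$ and $\tau':=\tau^{(T)}$. The $y_j$ are independent uniform samples from $[N]$, conditioned to be distinct and outside $T$. That event has probability $1-o(1)$, even given $y_1\notin T$. So for statements 1 and 2 we may take $y_2,\dots,y_k$ independent and uniform, at the cost of a factor $2$, with $d\Sigma_x=\sum_{i,j}R_{y_iy_j}$.

We first set aside a few indices so that the others interact weakly. For $I\subset[k]$, let $f_I:=\sum_{i\in I}\one_{y_i}$ and $\sigma_I:=\im\langle f_I,Rf_I\rangle\geq0$. Call $I$ \emph{closed} if, for all distinct $j,j'\notin I$,
\begin{equation}\label{eq:closed}
\im R_{y_jy_j}\leq M\tau',\qquad|(Rf_I)_{y_j}|^2\leq\frac{M\sigma_I}{N\eta},\qquad|R_{y_jy_{j'}}|^2\leq\frac{M\tau'}{N\eta}.
\end{equation}
Given $(y_i)_{i\in I}$, each inequality fails with probability at most $1/M$, by \eqref{eq:schur}, \eqref{eq:ward}, and Markov's inequality. Start from $I=\{1\}$. While $I$ is not closed, add to it one index or one pair that violates \eqref{eq:closed}. By successive conditioning, a prescribed sequence of $n$ additions consists of violations with probability at most $(2/M)^n$. There are at most $k^{2n}$ sequences. Taking $n=\lceil K\rceil$, we find that except with probability $N^{-\infty}$ there is a closed set $I\ni1$ with $|I|\leq3K$.

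By (R4), at least $k/2$ indices have $\im R_{y_jy_j}\geq\tau'/M$, except with probability $2^ko(1)^{k/2-1}=N^{-\infty}$. When both events hold, $Y_I:=\sum_{j\notin I}\im R_{y_jy_j}$ lies in $[\tau'/M,kM\tau']$. Write
\[
d\Sigma_x=\langle f_I,Rf_I\rangle+\sum_{j\notin I}R_{y_jy_j}+\cE.
\]
By \eqref{eq:scales} and (R1), $M/(N\eta)\leq2L^{-98}\tau'$. So \eqref{eq:closed} gives
\begin{equation}\label{eq:err}
|\cE|\leq2k\sqrt{\frac{M\sigma_I}{N\eta}}+k^2\sqrt{\frac{M\tau'}{N\eta}}\leq L^{-48}(\sigma_I+\tau')\leq\frac12(\sigma_I+Y_I).
\end{equation}
Hence $d\im\Sigma_x\geq Y_I/2$, which is statement 1.

For statement 2, set $\zeta_I:=d\zeta+\langle f_I,Rf_I\rangle$, $W:=\zeta_I+\sum_{j\notin I}R_{y_jy_j}$, and $r_I:=\im\zeta_I+\tau'/M$. On the same event, $|\cE|\leq\frac12\im W$ and $r_I\leq\im W\leq kM^2r_I$. Therefore
\[
\im\frac{-1}{\zeta+\Sigma_x}=d\im\frac{-1}{W+\cE}\leq6d\im\frac{-1}W\leq6dkM^2\frac{r_I}{(\re W)^2+r_I^2}.
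\]
For a deterministic $I$, condition on $(y_i)_{i\in I}$ and average the last fraction over all values of the other samples. As $r_I\geq1/\Xi$, (R2) shows that this average is $O(1)$. There are at most $k^{3K+1}=N^{o(1)}$ choices of $I$, and the exceptional event contributes $N^{-\infty}/\eta$. This proves the bound $M^3$. For \eqref{eq:small}, take $\zeta=z+ir$, and note that $|z+\Sigma_x|\leq r$ implies $\im\frac{-1}{\zeta+\Sigma_x}\geq\frac1{4r}$.

Finally, let $k=k_*$, take all $k$ samples independent, and set $r:=M\tau'+\eta\in[4/\Xi,1/L]$. Consider the event that
\begin{itemize}
\item $|\sum_j\re R_{y_jy_j}+dE|\leq r$,
\item the empty set is closed, and the $y_j$ are distinct and outside $T$,
\item some $j$ has $\im R_{y_jy_j}\geq\tau'/M$.
\end{itemize}
The first condition has probability at least $cr$ by (R3). The failure of the second is a union of at most $k^2$ events, each depending on at most two samples and having probability at most $2/M$. Given those two samples, the first condition has probability at most $Cr$ by (R2). So our event has probability at least $cr-Ck^2r/M-N^{-\infty}\geq cr/2$. Conditioning the samples to be distinct and outside $T$ only increases this. On the event, \eqref{eq:err} gives $|d(z+\Sigma_x)|\leq3kr$ and $d\im(z+\Sigma_x)\geq r/(2M^2)$. The expectation is therefore at least $c'/(dM^2)\geq M^{-3}$.
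\end{proof}

\subsection{The local law}

\begin{prop}\label{prop:improve}
W.v.h.p., $M^{-6}\theta\leq\tau\leq M^6\theta$.
\end{prop}

\begin{proof}
Let $Y:=N\eta\tau=\sum_x\eta u_x$ and $Y^{(x)}:=N\eta\tau^{(x)}$. By \eqref{eq:remove}, we always have $|Y-Y^{(x)}|\leq1$. Also $Y\leq N$.

By \eqref{eq:basic}, w.v.h.p.\ $Y\leq\sum_xY_x$, where $Y_x:=C(\eta u_x\one_{x\in\cV}+\eta^2)=O(1)$. If $G^{(x)}$ is regular, then Proposition \ref{prop:vertex} and \eqref{eq:bin} give $\E_xY_x\leq A_+/N$, where $A_+:=M^5N\eta\theta$. Hence, for $r>0$,
\[
r\,\P(Y\geq r)\leq\sum_x\E\big[Y_x\one_{Y^{(x)}\geq r-1}\big]+N^{-\infty}\leq A_+\P(Y\geq r-2)+N^{-\infty}.
\]
For $r\geq2A_+$, this says $\P(Y\geq r)\leq\frac12\P(Y\geq r-2)+N^{-\infty}$. Since $A_+\geq L^{100}$, iteration gives $\P(Y\geq4A_+)=N^{-\infty}$.

If $t\leq\eta$, the lower bound follows from \eqref{eq:basic}. Otherwise, let $A_-:=M^{-4}N\eta t\geq L^{95}$. If $G^{(x)}$ is regular, restricting to $\alpha_x=k_*$ and using Proposition \ref{prop:vertex} and \eqref{eq:bin} gives $\E_x\eta u_x\geq A_-/N$. Hence
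\[
r\,\P(Y\leq r)\geq\sum_x\E\big[\eta u_x\one_{Y^{(x)}\leq r-1}\big]\geq A_-\big(\P(Y\leq r-2)-N^{-\infty}\big).
\]
Iterating downward from $r=A_-/2$ gives $\P(Y\leq A_-/4)=N^{-\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
We show by induction that each $\cD_j:=\{z\in\cD:\eta\geq L^{-100-j/4}\}$ is controlled. On $\cD_0$ we have $\theta\asymp\eta$, and Lemma \ref{lem:basic} gives $\eta/(2K)\leq\tau\leq C\eta+CL^{-400}/\eta\leq C'\eta$.

Suppose $\cD_j$ is controlled. By Proposition \ref{prop:improve} with $M=L^{1/48}$, at each of its points $\tau/\theta\in[L^{-1/8},L^{1/8}]$ w.v.h.p. Let $E+i\eta\in\cD_{j+1}$ and $\eta'\in[\eta,L^{-100}]$. The interval $[\eta',L^{1/4}\eta']$ contains one of the finitely many numbers $\eta''=L^{-100-n/4}$ with $0\leq n\leq j$, and $E+i\eta''\in\cD_j$. As functions of $\eta$, the products $\eta\tau$ and $\eta\theta$ increase, while $\tau/\eta$ and $\theta/\eta$ decrease. So each of $\tau$ and $\theta$ changes by a factor of at most $L^{1/4}$ between $\eta''$ and $\eta'$. Thus $\cD_{j+1}$ is controlled.

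Since $\cD=\cD_j$ for a bounded $j$, all of $\cD$ is controlled. The theorem follows from Proposition \ref{prop:improve} by taking $\ell$ small.
\end{proof}

\section{Eigenvector Structure}\label{sec:vec}

Lemma \ref{lem:regular} and Proposition \ref{prop:vertex} are now available on all of $\cD$. We use them with $M=L$. For $E\in\cI$, let $z=E+i\eta\in\cD$ be the point with $N\eta\theta=L^{100}$, and set $\cM:=Nt^2=N^{2\rho(E)-1}$. Then $\eta\leq L^{50}N^{-1/2}$. We say that a unit eigenvector is \emph{near $E$} if its eigenvalue $\lambda$ satisfies $|\lambda-E|\leq\eta$. In that case $1+\cM\asymp N^{\gamma(\lambda)}$.

\subsection{Delocalization}

\begin{prop}\label{prop:deloc}
W.v.h.p., every unit eigenvector near $E$ satisfies $\|w\|_\infty^2\leq L^{104}/\cM$.
\end{prop}

\begin{proof}
By statement 1 of Proposition \ref{prop:vertex}, w.v.h.p.\ $\im\Sigma_x\geq L^{-3}\theta$ for all $x\notin\cL$. For these vertices, the spectral decomposition of $G$ and \eqref{eq:schur} give
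\[
w_x^2\leq2\eta u_x\leq\frac{2\eta}{\im\Sigma_x}\leq\frac{2L^{103}}{N\theta^2}\leq\frac{2L^{103}}{\cM}.
\]
Now let $x$ maximize $|w_x|$ over $\cL$. It has at most $K$ neighbors in $\cL$, so the eigenvalue equation gives $2|w_x|\leq Kd^{-1/2}|w_x|+\sqrt d\max_{y\notin\cL}|w_y|$. Hence $w_x^2\leq d\max_{y\notin\cL}w_y^2$.
\end{proof}

\subsection{Level sets}

Let $\sigma\in(0,1]$ and $B\geq1$ be deterministic. For $T\subset[N]$, let $\cA_T$ be the event that $T\subset\cV$ and that some unit eigenvector $w$ near $E$ satisfies $\sqrt\sigma\leq|w_x|\leq B\sqrt\sigma$ for all $x\in T$.

\begin{prop}\label{prop:level}
For every fixed $p\geq1$,
\[
\sum_{|T|=p}\P(\cA_T)\leq\Big(L^{108}B^2\big(\cM+\sqrt{\cM/\sigma}\big)\Big)^p+N^{-\infty}.
\]
\end{prop}

\begin{proof}
Fix $T$, condition on a regular $R:=G^{(T)}$, and set $V:=\theta+(N\sigma)^{-1/2}$. Since $NtV\leq\cM+2L^{50}\sqrt{\cM/\sigma}$, it suffices to show that $\P(\cA_T)\leq(L^{57}B^2tV)^p$.

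\emph{Step 1: Exact solutions off $T$.} For $x,y\in T$, define
\[
\phi_x:=\one_x-Rh_x,\qquad Z_{xy}:=(H-z)_{xy}-\langle h_x,Rh_y\rangle.
\]
Then $(H-z)\phi_x=\sum_{y\in T}Z_{xy}\one_y$. We have $Z_{xx}=-(z+\Sigma_x)$, so the Ward identity gives
\begin{equation}\label{eq:phinorm}
\eta\|\phi_x\|^2=|\im Z_{xx}|\leq|Z_{xx}|.
\end{equation}
Let $w$ be as in $\cA_T$, with eigenvalue $\lambda$. Pairing $w$ with $(H-z)\phi_x$ gives the first inequality below. For the second, note that $w-\sum_{y\in T}w_y\phi_y$ vanishes on $T$, and that off $T$ its image under $H-z$ is $(\lambda-z)w$. It therefore equals $(\lambda-z)Rw$, which has norm at most $\sqrt2$. Thus
\begin{equation}\label{eq:test}
\Big|\sum_{y\in T}Z_{xy}w_y\Big|\leq2\eta\|\phi_x\|,\qquad\Big\|\sum_{y\in T}w_y\phi_y\Big\|\leq3.
\end{equation}

\emph{Step 2: Finding a resonance.} For $I\subsetneq T$, let $P_I$ be the orthogonal projection onto the span of $\{\phi_y:y\in I\}$. We claim that on $\cA_T$, for every such $I$, one of the following holds.
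\begin{enumerate}
\item[(a)] Some $x\in T\setminus I$ has a neighbor in $T$.
\item[(b)] Some $x\in T\setminus I$ satisfies
\[
|Z_{xx}|\leq\frac{12\|P_Ih_x\|+8\eta\|\phi_x\|}{\sqrt\sigma}+\frac{16p^2B^2\|P_Ih_x\|^2}\eta.
\]
\item[(c)] Some distinct $x,x'\in T\setminus I$ satisfy $\max\{|Z_{xx}|,|Z_{x'x'}|\}\leq4pB|\langle h_x,Rh_{x'}\rangle|$.
\end{enumerate}
Let $x$ maximize $\Delta:=|Z_{xx}|$ over $T\setminus I$, and assume it has no neighbor in $T$. By \eqref{eq:phinorm} and \eqref{eq:test}, the vector $\Psi:=\sum_{y\in I}w_y\phi_y$ has norm at most $3+pB\sqrt{\sigma\Delta/\eta}$. Moreover, $\sum_{y\in I}Z_{xy}w_y=\langle h_x,\Psi\rangle=\langle P_Ih_x,\Psi\rangle$. The first inequality in \eqref{eq:test} now gives
\[
\sqrt\sigma\Delta\leq3\|P_Ih_x\|+pB\sqrt{\frac{\sigma\Delta}\eta}\,\|P_Ih_x\|+2\eta\|\phi_x\|+pB\sqrt\sigma\max_{x'\in T\setminus(I\cup\{x\})}|\langle h_x,Rh_{x'}\rangle|.
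\]
One of the four terms is at least $\sqrt\sigma\Delta/4$. The first three cases give (b), and the last gives (c).

\emph{Step 3: The cost of a resonance.} Let $\cV_x$ be the event $a(|E|-2\delta)d-p\leq|\Gamma_x\setminus T|\leq Kd$. It depends only on $h_x$, it holds on $\cA_T$, and it has probability at most $Lt$ by \eqref{eq:bin}. Let $F:[N]\to[0,\infty)$ be independent of $h_x$. Take a union bound over the position of $y$ in the list of neighbors, condition on that neighbor, and apply \eqref{eq:small}. This gives, conditionally on $F$,
\begin{equation}\label{eq:cost}
\P\Big(\cV_x,\ |Z_{xx}|\leq\max_{y\in\Gamma_x\setminus T}F(y)\Big)\leq L^5t\cdot\frac1N\sum_yF(y).
\end{equation}

Fix $I$ and condition on $(h_y)_{y\in I}$, which determines $P_I$. On $\cV_x$ we have $\|P_Ih_x\|\leq d\max_y\|P_I\one_y\|$ and $\|\phi_x\|\leq1+d\max_y\|R\one_y\|$, with maxima over $\Gamma_x\setminus T$. So (b) implies the event in \eqref{eq:cost} for
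\[
F(y)=Cd^2\Big(\frac{\|P_I\one_y\|+\eta+\eta\|R\one_y\|}{\sqrt\sigma}+\frac{B^2\|P_I\one_y\|^2}\eta\Big).
\]
The average of $\|P_I\one_y\|^2$ over $y\in[N]$ is at most $p/N$. The average of $\eta^2\|R\one_y\|^2$ is $\eta\tau^{(T)}\leq2L^{101}/N$. Together with \eqref{eq:scales}, these show that $F$ has average at most $L^{51}B^2V$. Thus, for a given $x$, the events (b) and $\cV_x$ hold together with conditional probability at most $L^{56}B^2tV$.

For (c), on $\cV_x\cap\cV_{x'}$ we have $|\langle h_x,Rh_{x'}\rangle|\leq d^2\max|R_{yy'}|$, over $y\in\Gamma_x\setminus T$ and $y'\in\Gamma_{x'}\setminus T$. Condition on one neighbor of each vertex, and apply \eqref{eq:small} to the two independent lists. By \eqref{eq:ward}, the events (c), $\cV_x$, and $\cV_{x'}$ hold together with conditional probability at most
\[
L^{10}t^2(4pBd^2)^2\frac{\tau^{(T)}}{N\eta}\leq(Bt\theta)^2.
\]

\emph{Step 4: Conclusion.} On $\cA_T$, start from $I=\emptyset$ and repeatedly add the vertex or pair given by Step 2, until $I=T$. There are $O(1)$ possibilities for the sequence of added vertices and their types. Fix one, and expose the vectors $h_x$ in this order. Each vertex of type (b) or (c) contributes a factor of at most $L^{56}B^2tV$ to its probability. Each vertex of type (a) contributes $\P(\cV_x)\leq Lt$. If there are $j$ vertices of type (a), then $T$ also spans at least $j/2$ edges. This event is independent of the $h_x$ and has probability at most $(p^2d/N)^{j/2}\leq\theta^j$. Multiplying these bounds proves the proposition.
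\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:scales}, there is a net of $O(N)$ points $E\in\cI$ such that every eigenvector with eigenvalue in $\cI$ is near one of them. So it suffices to prove the conclusions w.v.h.p.\ for the eigenvectors near a given $E$.

Take $B=\sqrt2$. If an eigenvector has $\sigma\leq w_x^2\leq2\sigma$ on $n\geq p$ vertices of $\cV$, then at least $(n/p)^p$ of the events $\cA_T$ occur. Since $p$ is arbitrary, Proposition \ref{prop:level} and Markov's inequality show that w.v.h.p., for every unit eigenvector near $E$,
\[
|\{x\in\cV:\sigma\leq w_x^2\leq2\sigma\}|\leq L^{110}\big(1+\cM+\sqrt{\cM/\sigma}\big).
\]
Set
\begin{equation}\label{eq:X}
s:=\frac{L^{-222}}{1+\cM},\qquad\cX:=\{x\in\cV:w_x^2>s\}.
\end{equation}
Summing over $\sigma=2^{-j}s\geq N^{-3}$ gives
\[
\|w|_{\cV\setminus\cX}\|^2\leq CL^{110}\big(s(1+\cM)+\sqrt{s\cM}\big)+2N^{-2}=O(1/L).
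\]
By Lemma \ref{lem:adk}, it follows that $\|w|_\cX\|^2\geq c_0/2$. In particular, $\|w\|_\infty^2\geq s$ and $c_0/(2\|w\|_\infty^2)\leq|\cX|\leq1/s$. Proposition \ref{prop:deloc} gives $\|w\|_\infty^2\leq\min\{1,L^{104}/\cM\}$. For small $\ell$, these inequalities prove \eqref{eq:sup} and the bounds on $|\cX|$.

For the decay, use Lemma \ref{lem:adk} to write $w=\sum_{x\in\cW}c_xv(x)+w'$ with $\|w'\|=o(1)$. The supports are disjoint, so $w_x=c_xv(x)_x+w'_x$ for $x\in\cW$. Hence
\[
\sum_{x\in\cW\setminus\cX}c_x^2\leq C\big(\|w|_{\cV\setminus\cX}\|^2+\|w'\|^2\big)=o(1).
\]
Thus $w$ is within $o(1)$ of $\sum_{x\in\cW\cap\cX}c_xv(x)$, and the decay of the $v(x)$ gives \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
If $\rho(E)\leq\rho_0$, then $\cM\leq N^{2\rho_0-1}\leq1$ and $\eta\geq N^{-1/2}$. So a net of $O(\sqrt N)$ such points $E$ suffices. The set $\cX$ from \eqref{eq:X} satisfies \eqref{eq:decay}, and $L^{-223}\leq w_x^2\leq1$ on $\cX$. Apply Proposition \ref{prop:level} with $\sigma=L^{-223}$ and $B^2=L^{223}$. The expected number of pairs $(E,T)$, with $E$ in the net and $|T|=p$, for which $\cA_T$ occurs is at most
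\[
C\sqrt N\big(L^{450}N^{\rho_0-1/2}\big)^p.
\]
Let $p=\lfloor1/(1-2\rho_0)\rfloor+1$. Then $p(\frac12-\rho_0)>\frac12$, so this expectation is $o(1)$ for small $\ell$. Hence with high probability $|\cX|<p$ for every eigenvector under consideration.

Now take $p=2$. With high probability, there are at most $L^{901}N^{2\rho_0-1/2}$ such pairs $(E,T)$. In an orthonormal family, at most $L^{223}$ vectors have $w_x^2\geq L^{-223}$ at a given vertex $x$. So at most $L^{1124}N^{2\rho_0-1/2}$ members of the family have $|\cX|\geq2$, and we take $\ell\leq\epsilon/1124$.
\end{proof}

\appendix
\section{Estimates}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:omega}, 1]
A given degree exceeds $Kd$ with probability at most $(e/K)^{Kd}=N^{-\infty}$. For a set $T$ of fixed size $p$, the variables $|\Gamma_x\setminus T|$, $x\in T$, are independent binomials. So all vertices of $T$ have degree at least $2d$ with probability at most $(N^{-b/b_*+o(1)})^p\leq L^{-499p}$. Markov's inequality for the $p$th factorial moment shows that there are more than $NL^{-400}$ such vertices with probability $O(L^{-99p})$. As $p$ is arbitrary, this is $N^{-\infty}$. The same argument with the lower tail shows that, for some $c>0$, w.v.h.p.\ at most $N^{1-c}$ vertices have degree less than $d/2+1$.
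\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:omega}, 2]
Let $s\leq N/d^4$ and $j=\lceil3s/2+K\rceil$. The probability that some set of size $s$ spans $j$ edges is at most
\[
\binom Ns\binom{\binom s2}j\Big(\frac dN\Big)^j\leq\Big(\frac{eN}s\Big)^s\Big(\frac{sd}N\Big)^j\leq\Big(ed^{3/2}\sqrt{\frac sN}\Big)^s\Big(\frac{sd}N\Big)^K\leq2^{-s}\Big(\frac{sd}N\Big)^K.
\]
The second factor is $N^{-\infty}$ for $s\leq\sqrt N$, and the first is $N^{-\infty}$ for $s>\sqrt N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:omega}, 3]
Fix $x$. In the graph with $x$ removed, let $S$ consist of the vertices of degree less than $d/2$ together with their neighbors. Every neighbor of $x$ counted in property 3 lies in $S$. By the proof of property 1, $|S|\leq N^{1-c/2}$ w.v.h.p. Since $S$ is independent of $\Gamma_x$, the probability that $|\Gamma_x\cap S|>K$ is at most $(dN^{-c/2})^K+N^{-\infty}=N^{-\infty}$.
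\end{proof}

\end{document}
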